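\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\f}{\varphi}
\newcommand{\g}{\gamma}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Kbar}{{\bar K}}
\newcommand{\hhat}{{\hat h}}
\newcommand{\den}{\operatorname{den}}
\renewcommand{\setminus}{\smallsetminus}
\renewcommand{\labelenumi}{\textup{(\alph{enumi})}}

\begin{document}

\title[Denominators in orbits]{Denominators and integral points in
orbits on projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\f$ be an endomorphism of $\PP^N$ of degree $d\ge2$ over a number
field, and let $D$ be a hypersurface that is invariant under $\f$, but
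not totally invariant. We prove that along every Zariski dense orbit,
the logarithm of the prime-to-$S$ denominator relative to $D$ is
eventually at least $cd^n$, and we bound the number of $S$-integral
points in the orbit uniformly. For an arbitrary non-exceptional
hypersurface we prove similar estimates for blocks of consecutive
iterates of effectively bounded length. This answers two questions of
Huang and Xie, and it answers a question of Levin and Yasufuku for
divisors having a periodic component.
\end{abstract}

\maketitle

\section*{Introduction}

Let $K$ be a number field, let $S$ be a finite set of places of $K$
containing the archimedean places, and let $D\subset\PP^N$ be the
hypersurface defined by a squarefree form $G\in K[x_0,\dots,x_N]$ of
degree $\delta\ge1$. The \emph{logarithmic $S$-denominator} of a point
$Q=[x]\in\PP^N(K)$ relative to $D$ is
\begin{equation}
  \label{eqn:den}
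  \den_S(D,Q)=\sum_{v\notin S}\frac{[K_v:\QQ_v]}{[K:\QQ]}
  \log\frac{\|G\|_v\|x\|_v^{\delta}}{|G(x)|_v}\in[0,\infty],
\end{equation}
and $Q$ is \emph{$S$-integral} relative to $D$ if this quantity is zero.
When $K=\QQ$ and both $G$ and $x$ are primitive, \eqref{eqn:den} is the
logarithm of the prime-to-$S$ part of the integer $G(x)$.

Let $\f:\PP^N\to\PP^N$ be a morphism of degree $d\ge2$ defined over $K$.
We call $D$ \emph{exceptional} if $\bigcup_{j\ge0}\f^{-j}(D)$ is again a
hypersurface. For $N=1$ and non-exceptional $D$,
Silverman~\cite{silverman} proved that an infinite orbit has only
finitely many $S$-integral points, and indeed that
$\den_S(D,\f^n(P))$ is asymptotic to $\delta h(\f^n(P))$. Analogues for
$N\ge2$ have been deduced from conjectures of Lang and
Vojta~\cite{levin-yasufuku,matsuzawa1,yasufuku1}. Levin and Yasufuku
asked whether $\f$ must have a nonempty proper totally invariant closed
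subset as soon as the $S$-integral points in some orbit are Zariski
dense; see~\cite{levin-yasufuku} and~\cite[Question~1.2]{huang-xie}.

Much less is known unconditionally. There are results that require the
pull-backs of $D$ to have many components in suitably general
position~\cite{grieve-noytaptim,mello,yasufuku2}.
Matsuzawa~\cite{matsuzawa2} gives an estimate outside a set of indices
of density zero, assuming a bound on multiplicities and that $D$
contains no periodic subvariety of positive dimension. Most recently,
Huang and Xie~\cite{huang-xie} considered an irreducible non-exceptional
curve $D\subset\PP^2$ that passes through no exceptional point of $\f$.
They showed that for some $r$, a Zariski dense orbit has only finitely
many blocks of $r+1$ consecutive $S$-integral points, and they deduced
that it has only finitely many $S$-integral points if $D$ is invariant.
They asked whether $r$ can be made effective, and whether the hypothesis
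on exceptional points can be
removed~\cite[Questions~5.1 and~5.2]{huang-xie}.

We answer both questions affirmatively in every dimension, and we
replace finiteness by a lower bound for denominators. Let $D$ be any
non-exceptional hypersurface. Our main result,
Theorem~\ref{thm:main}, provides an effectively computable integer
$r=r(N,d,\delta)$ such that every $P\in\PP^N(K)$ with Zariski dense
orbit satisfies
\[
  \max_{0\le j\le r}\den_S\bigl(D,\f^{n+j}(P)\bigr)\ge c\,d^n
  \quad\text{for all large $n$,}
\]
where $c>0$ does not depend on $S$. If in addition $\f(D)\subset D$,
then the maximum may be dropped, after decreasing $c$. Thus
\begin{equation}
  \label{eqn:introgrowth}
  \den_S\bigl(D,\f^{n}(P)\bigr)\ge c\,d^n
  \quad\text{for all large $n$.}
\end{equation}
Further, in this case, if $S$ contains the places of bad reduction of
$\f$, then
\begin{equation}
  \label{eqn:introcount}
  \#\bigl\{n\ge0:\text{$\f^n(P)$ is $S$-integral relative to $D$}\bigr\}
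  \le\g^{\#S},
\end{equation}
where $\g$ depends only on $N$, $d$, and $\delta$.

Since $h(\f^n(P))=O(d^n)$, the estimate~\eqref{eqn:introgrowth} has the
correct order of growth. Under our hypotheses it cannot be sharpened to
the asymptotic formula that holds on $\PP^1$; see
Remark~\ref{rmk:example}. It implies a positive answer to the question
of Levin and Yasufuku whenever $D$ has a periodic component. We do not
settle their question for arbitrary $D$.

The proof has two halves. A unit equation produces a nonconstant
rational function $\psi$ whose value has small height whenever several
consecutive iterates have small denominators. On the other hand, the
functions $\psi\circ\f^j$ define a rational fibration preserved by $\f$,
and we show that the canonical height of the fiber through $\f^n(P)$ is
a positive multiple of $d^n$. The fibers may have positive dimension and
may all pass through an exceptional point. Working with the fibers, in
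place of the points of the orbit, is what allows us to ignore such
points.

Section~\ref{sec:notation} fixes notation and collects some facts about
degrees. In Section~\ref{sec:escape} we bound the time that a dense
orbit can spend in a closed set. The height estimate for fibers is
proved in Section~\ref{sec:heights}, and the function $\psi$ is
constructed in Section~\ref{sec:units}, using two theorems of Evertse.
These ingredients are assembled in Section~\ref{sec:main}, and
Section~\ref{sec:invariant} treats invariant hypersurfaces.

\begin{remark}
The use of unit equations to study integral points relative to a divisor
with many components, with no assumption of general position, goes back
to Vojta~\cite[\S2.4]{vojta}. Bell, Chen, and Hossain~\cite{bch} applied
unit equations to the values of a rational function along an orbit. If
one wants only finiteness for points that are exactly integral, with no
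control on $r$, then their results offer another route. They do not give
the growth of denominators or the uniform counts, for which we need
Proposition~\ref{prop:fibers}.
\end{remark}

\section{Notation and Preliminary Estimates}
\label{sec:notation}

The following notation is used throughout.
\medskip

\begin{tabular}{ll}
$d_v$ & the weight $[K_v:\QQ_v]/[K:\QQ]$ of a place $v$ of $K$;\\[2pt]
$|\cdot|_v$ & the absolute value at $v$ extending the usual one on $\QQ$;\\[2pt]
$\|\cdot\|_v$ & the largest absolute value of a coordinate or coefficient;\\[2pt]
$h$ & the absolute logarithmic Weil height;\\[2pt]
$F$ & a tuple $(F_0,\dots,F_N)$ of forms of degree $d$ defining $\f$;\\[2pt]
$P_n$ & the point $\f^n(P)$.
\end{tabular}
\medskip

We write $\lambda_v(Q)$ for the logarithm that appears
in~\eqref{eqn:den}. It is nonnegative for nonarchimedean $v$, so
$\den_S(D,Q)$ can only decrease when $S$ is enlarged. A nonarchimedean
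place $v$ is \emph{good} if $\f$ has good reduction at $v$, and is
\emph{bad} otherwise. There are finitely many bad places, and at a good
place we have
\begin{equation}
  \label{eqn:good}
  \|F(x)\|_v=\|F\|_v\|x\|_v^d\qquad\text{for all $x\in K^{N+1}$.}
\end{equation}

Irreducibility always refers to $\Kbar$. The \emph{degree} of a closed
subset of $\PP^N$ is the sum of the degrees of its irreducible
components. We use three standard facts. The first two may be found
in~\cite{heintz}, and the third follows from the projection formula,
since $\f$ is finite and flat of degree $d^N$.
\begin{itemize}
\item[(D1)]
Intersecting a closed set with a hypersurface of degree $e$ multiplies
its degree by at most $e$.
\item[(D2)]
An irreducible subvariety of degree at most $\Delta$ is the common zero
set of the forms of degree $\Delta$ that vanish on it.
\item[(D3)]
For $Z$ closed, $\dim\f^{-1}(Z)=\dim Z$ and
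$\deg\f^{-1}(Z)\le d^N\deg Z$.
\end{itemize}

A rational function on $\PP^N$ has \emph{degree at most $e$} if it is a
quotient of two forms of degree $e$.

\begin{lemma}
\label{lemma:dependence}
Let $\theta_0,\dots,\theta_N\in K(\PP^N)$ have degree at most $e$, where
$e\ge1$, and put $E=\bigl((N+1)e\bigr)^N+1$. Then the monomials
$\theta_0^{e_0}\cdots\theta_N^{e_N}$ with $0\le e_i<E$ are linearly
dependent over $K$.
\end{lemma}

\begin{proof}
Clearing denominators turns these monomials into $E^{N+1}$ forms of
degree $M=(N+1)e(E-1)$. The space of such forms has dimension at most
$(M+1)^N\le\bigl((N+1)eE\bigr)^N<E^{N+1}$.
\end{proof}

\begin{lemma}
\label{lemma:exceptional}
If $D$ is exceptional, then the hypersurface
$D_\infty=\bigcup_{j\ge0}\f^{-j}(D)$ satisfies
$\f^{-1}(D_\infty)=D_\infty$. If $\f(D)\subset D$, then $D$ is
exceptional if and only if $\f^{-1}(D)=D$.
\end{lemma}

\begin{proof}
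Suppose that $D$ is exceptional. We have
$\f^{-1}(D_\infty)\subset D_\infty$, and $\f$ maps the set of components
of $\f^{-1}(D_\infty)$ onto the finite set of components of $D_\infty$.
So the two sets coincide, and $\f$ permutes them. If also
$\f(D)\subset D$, then the components of $D$ form a union of cycles of
this permutation, whence $\f^{-1}(D)=D$. The converse is clear.
\end{proof}

\section{An Escape Estimate}
\label{sec:escape}

A Zariski dense orbit is expected to meet a proper closed set only
finitely often, but this is a case of the dynamical Mordell--Lang
conjecture. The following weak substitute is enough for us. It is an
effective form of a familiar noetherian argument; for related bounds
see~\cite{novikov-yakovenko}. Define
\[
  \ell_{-1}(\Delta)=0,\qquad
  \ell_k(\Delta)=\Delta+\ell_{k-1}\bigl(\Delta^3d^{N\Delta}\bigr)
  \quad\text{for $k\ge0$.}
\]

\begin{lemma}
\label{lemma:escape}
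Let $Z\subset\PP^N$ be a closed set of dimension at most $k<N$ and
degree at most $\Delta$, where $\Delta\ge1$ is an integer. If $P$ has
Zariski dense orbit, then $P_n\notin Z$ for some
$0\le n\le\ell_k(\Delta)$.
\end{lemma}

\begin{proof}
We use induction on $k$. For $k=-1$ the set $Z$ is empty. In general,
let $V_1,\dots,V_s$ be the components of $Z$, so that $s\le\Delta$. For
each pair $(a,b)$ with $\f(V_a)\not\subset V_b$, use (D2) to choose a
form $B_{ab}$ of degree $\deg V_b$ that vanishes on $V_b$, but not on
$\f(V_a)$. Put
\[
  Y=\bigcup_{(a,b)}\bigl(V_a\cap\{B_{ab}\circ F=0\}\bigr),
  \qquad
  Z'=\bigcup_{0\le i<\Delta}\f^{-i}(Y).
\]
By (D1) we have $\dim Y<k$ and $\deg Y\le d\Delta^2$. Hence (D3) gives
$\dim Z'<k$ and $\deg Z'\le\Delta^3d^{N\Delta}$.

Suppose that $P_n,\dots,P_{n+\Delta}$ all lie in $Z$, and choose indices
$a_i$ with $P_{n+i}\in V_{a_i}$. Two of these indices are equal. If we
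had $\f(V_{a_i})\subset V_{a_{i+1}}$ for every $i<\Delta$, the orbit of
$P_n$ would therefore stay in $Z$, contrary to density. So
$\f(V_{a_i})\not\subset V_{a_{i+1}}$ for some $i<\Delta$. Then
$P_{n+i}\in Y$, and hence $P_n\in Z'$.

It follows that if $P_n\in Z$ for all $n\le\ell_k(\Delta)$, then
$P_n\in Z'$ for all $n\le\ell_{k-1}(\Delta^3d^{N\Delta})$. This
contradicts the induction hypothesis.
\end{proof}

\section{Heights of Fibers}
\label{sec:heights}

Let $\hhat:\PP^N(\Kbar)\to[0,\infty)$ be the canonical height attached
to $\f$~\cite{call-silverman}. It satisfies $\hhat=h+O(1)$ and
$\hhat\circ\f=d\,\hhat$. Following Zhang~\cite{zhang}, we measure a
subvariety by its essential minimum.

\begin{definition}
The \emph{essential minimum} of an irreducible subvariety
$V\subset\PP^N$ is
\[
  \mu(V)=\inf\bigl\{B:\text{$\{Q\in V(\Kbar):\hhat(Q)\le B\}$ is
  Zariski dense in $V$}\bigr\}.
\]
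\end{definition}

The next lemma is well known. We include the short proof.

\begin{lemma}
\label{lemma:essmin}
\leavevmode
\begin{enumerate}
\item
$\mu(\f(V))=d\,\mu(V)$.
\item
For each $\Delta$, only finitely many irreducible subvarieties $V$
defined over $K$ satisfy $\deg V\le\Delta$ and $\mu(V)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\f:V\to\f(V)$ is finite and surjective, so a subset of $V$ is
dense if and only if its image is dense. This gives (a).

For (b), let $I$ be the space of forms of degree $\Delta$ vanishing on
$V$. It is defined over $K$, and it determines $V$ by (D2). The points
of $V$ with $\hhat\le1$ are dense, and they satisfy $h\le C$ for a
constant $C$ depending only on $\f$. So the annihilator of $I$ has a
basis consisting of evaluations at no more than $M=\binom{N+\Delta}{N}$
of these points. The Pl\"ucker point of the annihilator is thus a
$K$-rational point of height at most $M\Delta C+\log M!$. Northcott's
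theorem leaves finitely many possibilities.
\end{proof}

The height of a single value $\psi(P_n)$ of a rational function is hard
to bound from below, because its numerator and denominator may have a
large common factor. We now show that this cannot spoil several
consecutive values. The underlying geometric principle is that a
polarized endomorphism induces a polarized endomorphism on the base of
an invariant fibration; compare~\cite{nakayama-zhang}. Our argument does
not require a model of the base.

\begin{proposition}
\label{prop:fibers}
Let $\psi=A/B$ be a nonconstant rational function, where $A$ and $B$ are
forms of degree $e$ over $K$. There are integers $1\le t\le N$ and
$\Delta\ge1$ and a hypersurface $Y\subset\PP^N$, with $\Delta$ and
$\deg Y$ effectively bounded in terms of $N$, $d$, and $e$, such that
the map
\[
  \pi=(\psi,\psi\circ\f,\dots,\psi\circ\f^{t-1})
\]
is regular outside $Y$ and has the following properties. Let
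$P\in\PP^N(K)$ have Zariski dense orbit, and put
$\mathcal{N}=\{n\ge0:P_n\notin Y\}$.
\begin{enumerate}
\item
The map $n\mapsto\pi(P_n)$ takes each value at most $\Delta$ times on
$\mathcal{N}$.
\item
There is a constant $c_0>0$ such that
\[
  \max_{0\le j<t}h\bigl(\psi(P_{n+j})\bigr)\ge c_0d^n
  \quad\text{for all large $n\in\mathcal{N}$.}
\]
\item
If the field generated over $K$ by all of the functions $\psi\circ\f^j$
has transcendence degree $N$, then we may take $c_0=\hhat(P)/\kappa$,
where $\kappa$ is effectively computable from $N$, $d$, and $e$.
\end{enumerate}
\end{proposition}

\begin{proof}
In this proof, \emph{bounded} means effectively bounded in terms of $N$,
$d$, and $e$. Write $\psi_j=\psi\circ\f^j=A_j/B_j$, where
$A_j=A\circ F^j$ and $B_j=B\circ F^j$. Let $t$ be the largest integer
for which $\psi_0,\dots,\psi_{t-1}$ are algebraically independent over
$K$. Then $1\le t\le N$, and $\psi_t$ is algebraic over
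$K(\pi)=K(\psi_0,\dots,\psi_{t-1})$. Composing with $\f^j$ shows that
$\psi_{t+j}$ is algebraic over $K(\psi_j,\dots,\psi_{t+j-1})$. By
induction,
\begin{equation}
  \label{eqn:algebraic}
  \text{every $\psi_j$ is algebraic over $K(\pi)$.}
\end{equation}

Let $z_i=x_i/x_0$ for $1\le i\le N$. Choose $w_1,\dots,w_{N-t}$ among
the $z_i$ so that
\[
  \theta=(\theta_1,\dots,\theta_N)
  =(\psi_0,\dots,\psi_{t-1},w_1,\dots,w_{N-t})
\]
is a transcendence basis of $K(\PP^N)$. By
Lemma~\ref{lemma:dependence}, each $z_i$ satisfies a nontrivial
polynomial relation of bounded degree with $\theta_1,\dots,\theta_N$.
This relation must involve $z_i$. Let $L_i(\theta)\ne0$ be its leading
coefficient as a polynomial in $z_i$.

Let $\Omega$ be the open set on which $x_0$, the forms
$B_0,\dots,B_{t-1}$, the functions $L_i(\theta)$, and the Jacobian
determinant $\det(\partial\theta_i/\partial z_j)$ are all nonzero. Its
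complement $Y$ is a hypersurface of bounded degree. On $\Omega$ the map
$\theta$ is \'etale, so $\pi$ is smooth. The height of a root of a
nonzero polynomial exceeds the height of the polynomial by at most
$\log2$, and therefore
\begin{equation}
  \label{eqn:quasifinite}
  \hhat(Q)\le\kappa_0\max_i h\bigl(\theta_i(Q)\bigr)+O(1)
  \qquad\text{for all $Q\in\Omega(\Kbar)$,}
\end{equation}
where $\kappa_0\ge1$ is bounded and the $O(1)$ is independent of $Q$.

For $Q\in\Omega(K)$, the fiber of $\pi|_\Omega$ through $Q$ is smooth,
so exactly one of its irreducible components contains $Q$. Let $V_Q$ be
the closure of this component in $\PP^N$. It has dimension $N-t<N$, and
by uniqueness it is defined over $K$. It is an irreducible component of
the set
\begin{equation}
  \label{eqn:fiber}
  \bigl\{A_j-\psi_j(Q)B_j=0\ \text{for $0\le j<t$}\bigr\},
\end{equation}
which by (D1) has degree at most $\Delta=\prod_{j<t}ed^j$.

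We claim that
\begin{equation}
  \label{eqn:transport}
  \f^n(V_Q)=V_{\f^n(Q)}
  \qquad\text{whenever $Q$ and $\f^n(Q)$ lie in $\Omega(K)$.}
\end{equation}
Nothing is assumed here about the intermediate iterates. Let
$U=\Omega\cap\f^{-n}(\Omega)$, which is a neighborhood of $Q$, and let
$0\le j<t$. The function $\psi_{n+j}$ is regular on $U$, and
\eqref{eqn:algebraic} gives
\[
  \mathrm{d}\psi_{n+j}\wedge\mathrm{d}\psi_0\wedge\dots\wedge
  \mathrm{d}\psi_{t-1}=0.
\]
The differentials $\mathrm{d}\psi_0,\dots,\mathrm{d}\psi_{t-1}$ are
independent at each point of $V_Q\cap U$, and their common kernel is the
tangent space of $V_Q$. Hence $\psi_{n+j}$ has zero differential on the
smooth irreducible variety $V_Q\cap U$, and so it is constant there.
Thus $\f^n(V_Q\cap U)$ is an irreducible subset of a fiber of
$\pi|_\Omega$, and it contains $\f^n(Q)$. This proves that
$\f^n(V_Q)\subset V_{\f^n(Q)}$. Both sides are closed and irreducible of
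the same dimension, since $\f$ is finite, so
\eqref{eqn:transport} follows.

Now write $V_n=V_{P_n}$ for $n\in\mathcal{N}$. The set $\mathcal{N}$ is
infinite, because the orbit is dense. The varieties $V_n$ are pairwise
distinct. Indeed, if $V_n=V_m$ with $n<m$, then $\f^{m-n}(V_n)=V_n$
by~\eqref{eqn:transport}, and the orbit of $P_n$ lies in the proper
closed set $\bigcup_{i<m-n}\f^i(V_n)$. The set~\eqref{eqn:fiber} depends
only on $\pi(Q)$ and has at most $\Delta$ components, so we have
proved~(a).

Next we bound the essential minimum of a fiber. For $Q\in\Omega(K)$, the
functions $w_1,\dots,w_{N-t}$ define an \'etale map from $V_Q\cap\Omega$
to affine space of dimension $N-t$. So the points of $V_Q\cap\Omega$ at
which all of the $w_i$ are roots of unity are dense in $V_Q$.
Applying~\eqref{eqn:quasifinite} to these points gives
\begin{equation}
  \label{eqn:mubound}
  \mu(V_Q)\le\kappa_0\max_{0\le j<t}h\bigl(\psi_j(Q)\bigr)+O(1).
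\end{equation}

The $V_n$ form an infinite collection of varieties over $K$ of degree at
most $\Delta$. By Lemma~\ref{lemma:essmin}(b), there is an
$m\in\mathcal{N}$ with $\mu(V_m)>0$. For $n\in\mathcal{N}$ with
$n\ge m$, we combine Lemma~\ref{lemma:essmin}(a),
\eqref{eqn:transport}, and~\eqref{eqn:mubound} to obtain
\[
  d^{n-m}\mu(V_m)=\mu(V_n)
  \le\kappa_0\max_{0\le j<t}h\bigl(\psi(P_{n+j})\bigr)+O(1).
\]
This proves (b) with $c_0=d^{-m}\mu(V_m)/(2\kappa_0)$. Under the
hypothesis of (c), we have $t=N$ by~\eqref{eqn:algebraic}. Then
$V_m=\{P_m\}$ and $d^{-m}\mu(V_m)=\hhat(P)$, which gives (c).
\end{proof}

\section{A Unit Equation Attached to a Hypersurface}
\label{sec:units}

Our Diophantine input consists of two consequences of the subspace
theorem. A solution of $y_0+\dots+y_k=0$ is \emph{nondegenerate} if no
proper nonempty subsum vanishes.

\begin{theorem}[Evertse]
\label{thm:evertse}
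Let $k\ge2$.
\begin{enumerate}
\item
There is a constant $C=C(K,S,k)$ such that every nondegenerate solution
$y\in K^{k+1}$ of $y_0+\dots+y_k=0$ satisfies
\[
  h\bigl([y_0,\dots,y_k]\bigr)
  \le2\sum_{v\notin S}d_v\sum_{i=0}^k\log\frac{\|y\|_v}{|y_i|_v}+C.
\]
\item
For $b_1,\dots,b_k\in K^*$, the equation $b_1\xi_1+\dots+b_k\xi_k=1$ has
at most $(2^{35}k^2)^{k^3\#S}$ solutions in $S$-units for which no
nonempty subsum of the left-hand side vanishes.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (a) is~\cite[Theorem~1]{evertse84} with exponent $1/2$, rewritten
using the product formula and the finiteness of the class group. Part
(b) is~\cite[Theorem~3]{evertse95}.
\end{proof}

From now on, $\g_1,\g_2,\dots$ denote positive constants that are
effectively computable from $N$, $d$, and $\delta$.

\begin{proposition}
\label{prop:units}
Suppose that $D$ is not exceptional. There are a hypersurface $Z_0$ and
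a nonconstant function $\psi\in K(\PP^N)$, regular outside $Z_0$, both
of degree at most $\g_1$, such that the following statements hold for
every $S$ containing the bad places.
\begin{enumerate}
\item
For $Q\in\PP^N(K)\setminus Z_0$ we have
\[
  h\bigl(\psi(Q)\bigr)\le
  \g_2\max_{0\le j\le N+1}\den_S\bigl(D,\f^j(Q)\bigr)+O(1),
\]
where the $O(1)$ is independent of $Q$.
\item
The function $\psi$ takes at most $\g_3^{\#S}$ values on the set of
$Q\in\PP^N(K)\setminus Z_0$ for which $Q,\f(Q),\dots,\f^{N+1}(Q)$ are
all $S$-integral.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the rational functions
\[
  u=\frac{G\circ F}{G^d}
  \qquad\text{and}\qquad
  u_j=u\circ\f^j\quad\text{for $0\le j\le N$.}
\]
We first check that no monomial $u_0^{e_0}\cdots u_N^{e_N}$ with integer
exponents, not all zero, is constant. Its divisor is $p(\f^*)D$, where
$p(T)=(T-d)\sum e_jT^j\ne0$. If this divisor were zero, then the
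divisors $(\f^*)^jD$ for $j\ge0$ would span a finite-dimensional
$\QQ$-vector space. They would then involve only finitely many
irreducible hypersurfaces, and $D$ would be exceptional.

Each $u_j$ has degree at most $\delta d^{N+1}$. By
Lemma~\ref{lemma:dependence}, the monomials in the $u_j$ with exponents
in $[0,E)$ are linearly dependent, where
$E=\bigl((N+1)\delta d^{N+1}\bigr)^N+1$. Choose a relation
\begin{equation}
  \label{eqn:relation}
  a_0m_0+\dots+a_km_k=0,\qquad a_i\in K^*,
\end{equation}
among these monomials with as few terms as possible. No proper nonempty
subsum of~\eqref{eqn:relation} vanishes identically. By the previous
paragraph we have $k\ge2$, and the function $\psi=m_1/m_0$ is
nonconstant. Let $Z_0$ be the union of $D,\f^{-1}(D),\dots,\f^{-N-1}(D)$
and the zero divisors of all proper nonempty subsums. Since $k<E^{N+1}$,
the degrees of $\psi$ and $Z_0$ are bounded as required. Neither of them
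depends on $S$.

Let $Q\in\PP^N(K)\setminus Z_0$ and $v\notin S$. From~\eqref{eqn:good}
and the definition of $\lambda_v$ we find that
\begin{equation}
  \label{eqn:logu}
  \log|u_j(Q)|_v
  =d\,\lambda_v\bigl(\f^j(Q)\bigr)-\lambda_v\bigl(\f^{j+1}(Q)\bigr)
   +\log\bigl(\|F\|_v^\delta\|G\|_v^{1-d}\bigr).
\end{equation}
The last term is independent of $Q$, and it is zero for all but finitely
many $v$. Let $M$ denote the maximum in (a). Then
\[
  \sum_{v\notin S}d_v\bigl|\log|u_j(Q)|_v\bigr|\le(d+1)M+O(1)
  \qquad\text{for $0\le j\le N$.}
\]
The numbers $y_i=a_im_i(Q)$ form a nondegenerate solution of
$y_0+\dots+y_k=0$. Each ratio $y_{i'}/y_i$ is a constant times a
monomial in the $u_j(Q)$ whose exponents have absolute value less than
$E$. Hence
\[
  \sum_{v\notin S}d_v\log\frac{\|y\|_v}{|y_i|_v}\le E(N+1)(d+1)M+O(1)
  \qquad\text{for $0\le i\le k$.}
\]
Since $h(\psi(Q))\le h([y_0,\dots,y_k])+O(1)$,
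Theorem~\ref{thm:evertse}(a) gives (a).

For (b), we may assume that the set in question is nonempty. Fix a point
$Q_0$ in it, and let $Q$ be any point in it. By~\eqref{eqn:logu}, the
quotients $u_j(Q)/u_j(Q_0)$ are $S$-units. So the numbers
\[
  \xi_i=\frac{m_i(Q)\,m_0(Q_0)}{m_0(Q)\,m_i(Q_0)},\qquad 1\le i\le k,
\]
are $S$-units. They satisfy $\sum b_i\xi_i=1$ with no vanishing subsum,
where the coefficients $b_i=-a_im_i(Q_0)/\bigl(a_0m_0(Q_0)\bigr)$ do not
depend on $Q$. As $\psi(Q)=\xi_1\psi(Q_0)$, the desired bound follows
from Theorem~\ref{thm:evertse}(b).
\end{proof}

\section{A Lower Bound for Denominators of Consecutive Iterates}
\label{sec:main}

We can now state and prove the main theorem, which applies to every
non-exceptional hypersurface.

\begin{theorem}
\label{thm:main}
Let $N\ge1$, $d\ge2$, and $\delta\ge1$. There are effectively computable
constants $r$, $\g_4$, and $\g_5$, depending only on $N$, $d$, and
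$\delta$, with the following properties. Let $K$ be a number field, let
$\f:\PP^N\to\PP^N$ be a morphism of degree $d$ over $K$, let $D$ be a
non-exceptional hypersurface of degree $\delta$ over $K$, and let
$P\in\PP^N(K)$ have Zariski dense orbit.
\begin{enumerate}
\item
There is a constant $c=c(\f,D,P)>0$ such that for every $S$,
\[
  \max_{0\le j\le r}\den_S(D,P_{n+j})\ge c\,d^n
  \quad\text{for all sufficiently large $n$.}
\]
\item
If $S$ contains the bad places, then
\[
  \#\bigl\{n\ge0:\text{$P_n,\dots,P_{n+r}$ are all $S$-integral}\bigr\}
  \le\g_4^{\#S}.
\]
\item
Suppose that $\f$ preserves no nontrivial rational fibration, in the
sense that no field $K\subset L\subset K(\PP^N)$ with $\f^*L\subset L$
has transcendence degree strictly between $0$ and $N$. Then in
\textup{(a)} we may take $c=\hhat(P)/\g_5$.
\end{enumerate}
\end{theorem}

Some comments on the statement will precede the proof.

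\begin{remark}
In~\cite{huang-xie}, a set $R$ is called $(D,S)$-integral if
$\lambda_v\le c_v$ on $R$ for all $v\notin S$, where almost all of the
$c_v$ are zero. The function $\den_S(D,\cdot\,)$ is bounded on such a
set. So (a) shows that only finitely many blocks $P_n,\dots,P_{n+r}$ lie
in $R$. This answers Questions~5.1 and~5.2 of~\cite{huang-xie} for
blocks, with an $r$ that is independent of $K$, $S$, $R$, and the
coefficients of $\f$ and $D$. The part of Question~5.2 that concerns
invariant curves is answered by Corollary~\ref{cor:invariant}. The index
beyond which (a) holds depends on $S$, and our proof does not compute
it, because Theorem~\ref{thm:evertse}(a) is ineffective.
\end{remark}

\begin{remark}
The hypothesis on $D$ is necessary. If $D$ is exceptional, then the
equality $\f^{-1}(D_\infty)=D_\infty$ of Lemma~\ref{lemma:exceptional}
persists modulo almost all primes. So for any $P\notin D_\infty$, the
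entire orbit of $P$ is $S$-integral once $S$ is large enough.
\end{remark}

\begin{remark}
\label{rmk:example}
Some hypothesis is needed in (c). Take $\f=[x^2,y^2,z^2]$, the invariant
line $D=\{x=y\}$, and the point $P=[3,2,5^k]$ with $k\ge1$. The line is
not exceptional, although it passes through the totally invariant point
$[0,0,1]$. The orbit is Zariski dense, since distinct monomials grow
along it at distinct rates. For $K=\QQ$ and $S=\{\infty\}$ we have
\[
  \frac{\den_S(D,P_n)}{h(P_n)}
  =\frac{\log(3^{2^n}-2^{2^n})}{2^nk\log5}
  \longrightarrow\frac{\log3}{k\log5}.
\]
The limit is positive, but it can be made arbitrarily small.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\psi$ and $Z_0$ from Proposition~\ref{prop:units}. Apply
Proposition~\ref{prop:fibers} to $\psi$ to obtain $t$, $\Delta$, $Y$,
and $\pi$. By (D3), the hypersurface
\[
  Z=Y\cup\bigcup_{0\le j<N}\f^{-j}(Z_0)
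\]
has degree at most some integer $\g_6$. We set
\[
  \ell=\ell_{N-1}(\g_6)\qquad\text{and}\qquad r=\ell+2N.
\]
Every $P_n$ has Zariski dense orbit. So Lemma~\ref{lemma:escape} lets us
choose, for each $n\ge0$, an index $m=m(n)$ satisfying
\[
  n\le m\le n+\ell\qquad\text{and}\qquad P_m\notin Z.
\]
Then $P_m\notin Y$, and $P_{m+j}\notin Z_0$ for $0\le j<t$. When
Proposition~\ref{prop:units} is applied to these $t$ points, the
iterates that occur have indices between $n$ and
$m+(t-1)+(N+1)\le n+r$.

To prove (a), we may enlarge $S$ so that it contains the bad places,
since this does not increase denominators. For large $n$,
Propositions~\ref{prop:fibers}(b) and~\ref{prop:units}(a) give
\[
  c_0d^n\le c_0d^m\le\max_{0\le j<t}h\bigl(\psi(P_{m+j})\bigr)
  \le\g_2\max_{0\le j\le r}\den_S(D,P_{n+j})+O(1).
\]
The constants $c_0$ and $\g_2$ do not depend on $S$, and the $O(1)$ does
not depend on $n$. Thus (a) holds with $c=c_0/(2\g_2)$.

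For (b), suppose that $P_n,\dots,P_{n+r}$ are $S$-integral. By
Proposition~\ref{prop:units}(b), each of the $t$ coordinates of
$\pi(P_m)$ lies in a fixed set with at most $\g_3^{\#S}$ elements, where
we may assume that $\g_3\ge1$. Proposition~\ref{prop:fibers}(a) then
leaves at most $\Delta\g_3^{N\#S}$ possibilities for $m$. Each $m$
arises from at most $\ell+1$ values of $n$, so the number of such $n$ is
at most
\[
  (\ell+1)\Delta\g_3^{N\#S}\le\bigl((\ell+1)\Delta\g_3^N\bigr)^{\#S}.
\]
This proves (b).

Finally, the field $L$ generated over $K$ by the functions
$\psi\circ\f^j$ satisfies $\f^*L\subset L$ and has positive
transcendence degree. Under the hypothesis of (c), its transcendence
degree is therefore $N$, and Proposition~\ref{prop:fibers}(c) gives the
stated value of $c$.
\end{proof}

\section{Integral Points Relative to an Invariant Hypersurface}
\label{sec:invariant}

When $D$ is invariant, the denominators at good places cannot decrease
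along an orbit. This converts Theorem~\ref{thm:main} into a statement
about individual iterates. The passage from blocks to invariant divisors
follows an idea of Huang and Xie~\cite[\S3.3]{huang-xie}.

\begin{corollary}
\label{cor:invariant}
Let $\f:\PP^N\to\PP^N$ be a morphism of degree $d\ge2$ over $K$, and let
$D$ be a hypersurface of degree $\delta$ over $K$ satisfying
\[
  \f(D)\subset D\qquad\text{and}\qquad\f^{-1}(D)\ne D.
\]
Let $P\in\PP^N(K)$ have Zariski dense orbit.
\begin{enumerate}
\item
There is a constant $c>0$ such that for every $S$ we have
$\den_S(D,P_n)\ge c\,d^n$ for all sufficiently large $n$.
\item
If $S$ contains the bad places and $P_n$ is $S$-integral relative to
$D$, then $n<\g_7^{\#S}$. In particular, the orbit contains at most
$\g_7^{\#S}$ such points. Here $\g_7\ge2$ is an integer depending only
on $N$, $d$, and $\delta$.
\end{enumerate}
\end{corollary}

\begin{proof}
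By Lemma~\ref{lemma:exceptional}, the hypersurface $D$ is not
exceptional. Since $G$ is squarefree and $\f(D)\subset D$, we can write
$G\circ F=GG'$ with $G'$ a form of degree $(d-1)\delta$. Let $v$ be a
good place. Gauss's lemma gives $\|G'\|_v\le\|F\|_v^\delta$, so
\[
  |G(F(x))|_v\le|G(x)|_v\,\|F\|_v^\delta\,\|x\|_v^{(d-1)\delta}.
\]
Together with~\eqref{eqn:good}, this says that
$\lambda_v(\f(Q))\ge\lambda_v(Q)$ for all $Q\in\PP^N(K)$. Hence, if $S$
contains the bad places, the sequence $\den_S(D,P_n)$ is nondecreasing.

In proving (a), we may enlarge $S$ so that it contains the bad places.
Theorem~\ref{thm:main}(a) then gives
\[
  \den_S(D,P_n)=\max_{0\le j\le r}\den_S(D,P_{n-r+j})\ge cd^{-r}\cdot d^n
\]
for large $n$, which is the required estimate.

If $P_n$ is $S$-integral, then so are $P_0,\dots,P_{n-1}$.
Theorem~\ref{thm:main}(b) yields $n+1-r\le\g_4^{\#S}$, and so (b) holds
for any integer $\g_7\ge r+\g_4$.
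\end{proof}

\begin{corollary}
\label{cor:LY}
Let $D$ be a hypersurface over $K$ having an irreducible component $H$
that is periodic under $\f$. If some Zariski dense orbit in $\PP^N(K)$
contains infinitely many points on which $\den_S(D,\cdot\,)$ is bounded,
then the hypersurface $\bigcup_{j\ge0}\f^j(H)$ is totally invariant
under $\f$.
\end{corollary}

\begin{proof}
Replacing $K$ by a finite extension, and $S$ by the set of places above
it, does not change~\eqref{eqn:den}. So we may assume that $H$ is
defined over $K$. Gauss's lemma gives
$\den_S(H,\cdot\,)\le\den_S(D,\cdot\,)$.

Choose $k\ge1$ with $\f^k(H)=H$, and let $P$ be the initial point of the
orbit. The $\f^k$-orbits of $P_0,\dots,P_{k-1}$ are the images of the
first of them under finite surjective maps, and their union is dense. So
each of them is dense. One of them contains infinitely many points on
which $\den_S(H,\cdot\,)$ is bounded. Corollary~\ref{cor:invariant}(a),
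applied to $\f^k$, forces $\f^{-k}(H)=H$.

It follows that $H$ is exceptional for $\f$. By
Lemma~\ref{lemma:exceptional}, the hypersurface
$H_\infty=\bigcup_{j<k}\f^{-j}(H)$ is totally invariant. Since $\f$ is
surjective, we have $\f^{-j}(H)=\f^{k-j}(\f^{-k}(H))=\f^{k-j}(H)$ for
$0\le j<k$, so $H_\infty=\bigcup_{j\ge0}\f^j(H)$.
\end{proof}

This answers the question of Levin and Yasufuku for divisors with a
periodic component. We conclude by writing out
Corollary~\ref{cor:invariant} for a coordinate hyperplane over $\QQ$.

\begin{corollary}
Let $\f=[F_0,\dots,F_N]$ be a morphism of degree $d\ge2$ over $\QQ$ such
that $F_0$ is divisible by $x_0$, but not by $x_0^d$. Let
$P\in\PP^N(\QQ)$ have Zariski dense orbit, and write
$P_n=[a_0(n),\dots,a_N(n)]$ with relatively prime integer coordinates.
\begin{enumerate}
\item
There is an $\eta>0$ such that for every finite set $T$ of primes and
all sufficiently large $n$, the prime-to-$T$ part of $|a_0(n)|$ is at
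least $\max_i|a_i(n)|^\eta$.
\item
If $\f$ has $b$ bad primes, then for $n\ge1$ the integer $a_0(n)$ has at
least $(\log n)/(\log\g_7)-b-1$ distinct prime factors.
\end{enumerate}
\end{corollary}

\begin{proof}
The hyperplane $D=\{x_0=0\}$ satisfies the hypotheses of
Corollary~\ref{cor:invariant}. We have $a_0(n)\ne0$, because $D$ is
invariant and the orbit is dense. Part (a) follows from
Corollary~\ref{cor:invariant}(a) and the estimate
\[
  \log\max_i|a_i(n)|=d^n\hhat(P)+O(1).
\]
For (b), let $S$ consist of the archimedean place, the bad primes, and
the primes dividing $a_0(n)$. Then $P_n$ is $S$-integral, so
$n<\g_7^{\#S}$ by Corollary~\ref{cor:invariant}(b).
\end{proof}

\begin{thebibliography}{99}

\bibitem{bch}
J.~P. Bell, S.~Chen, and E.~Hossain,
\emph{Rational dynamical systems, $S$-units, and $D$-finite power
series}, Algebra Number Theory \textbf{15} (2021), 1699--1728.

\bibitem{call-silverman}
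G.~S. Call and J.~H. Silverman,
\emph{Canonical heights on varieties with morphisms},
Compositio Math. \textbf{89} (1993), 163--205.

\bibitem{evertse84}
J.-H. Evertse,
\emph{On sums of $S$-units and linear recurrences},
Compositio Math. \textbf{53} (1984), 225--244.

\bibitem{evertse95}
J.-H. Evertse,
\emph{The number of solutions of decomposable form equations},
Invent. Math. \textbf{122} (1995), 559--601.

\bibitem{grieve-noytaptim}
N.~Grieve and C.~Noytaptim,
\emph{On non-Zariski density of $(D,S)$-integral points in forward
orbits and the subspace theorem},
J. Number Theory \textbf{265} (2024), 36--47.

\bibitem{heintz}
J.~Heintz,
\emph{Definability and fast quantifier elimination in algebraically
closed fields}, Theoret. Comput. Sci. \textbf{24} (1983), 239--277.

\bibitem{huang-xie}
K.~Huang and J.~Xie,
\emph{Integral points on the orbits for endomorphisms of projective
spaces}, arXiv:2612.23912.

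\bibitem{levin-yasufuku}
A.~Levin and Y.~Yasufuku,
\emph{Integral points and orbits of endomorphisms on the projective
plane}, Trans. Amer. Math. Soc. \textbf{371} (2019), 971--1002.

\bibitem{matsuzawa1}
Y.~Matsuzawa,
\emph{Growth of local height functions along orbits of self-morphisms on
projective varieties}, Int. Math. Res. Not. (2023), no.~4, 3533--3575.

\bibitem{matsuzawa2}
Y.~Matsuzawa,
\emph{Existence of arithmetic degrees for generic orbits and dynamical
Lang--Siegel problem}, arXiv:2407.03097.

\bibitem{mello}
J.~Mello,
\emph{On sparsity of integral points in orbits and correspondences with
big pullbacks under iterates}, arXiv:2501.04642.

\bibitem{nakayama-zhang}
N.~Nakayama and D.-Q. Zhang,
\emph{Polarized endomorphisms of complex normal varieties},
Math. Ann. \textbf{346} (2010), 991--1018.

\bibitem{novikov-yakovenko}
D.~Novikov and S.~Yakovenko,
\emph{Trajectories of polynomial vector fields and ascending chains of
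polynomial ideals}, Ann. Inst. Fourier \textbf{49} (1999), 563--609.

\bibitem{silverman}
J.~H. Silverman,
\emph{Integer points, Diophantine approximation, and iteration of
rational maps}, Duke Math. J. \textbf{71} (1993), 793--829.

\bibitem{vojta}
P.~Vojta,
\emph{Diophantine Approximations and Value Distribution Theory},
Lecture Notes in Math. 1239, Springer, 1987.

\bibitem{yasufuku1}
Y.~Yasufuku,
\emph{Integral points and relative sizes of coordinates of orbits in
$\PP^N$}, Math. Z. \textbf{279} (2015), 1121--1141.

\bibitem{yasufuku2}
Y.~Yasufuku,
\emph{Uniformity of quasi-integral points of bounded degree in
higher-dimensional orbits},
Math. Proc. Cambridge Philos. Soc. \textbf{178} (2025), 15--29.

\bibitem{zhang}
S.~Zhang,
\emph{Small points and adelic metrics},
J. Algebraic Geom. \textbf{4} (1995), 281--300.

\end{thebibliography}

\end{document}
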